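\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{criterion}[theorem]{Criterion}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{problem}{Realization Problem}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title{On realization of maps beyond the metastable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Which continuous maps $f\colon X\to Q$ are limits of embeddings, and which are limits of isotopies? In the metastable range both questions are decided by the square $f\times f$. We treat smooth embeddings of a closed $n$-manifold in an $m$-manifold for all $m\ge n+3$ and show that:

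1) embeddings obey a $C^0$-dense parametric $h$-principle, whose formal solutions are coherent embeddings of germs at finite sets of bounded size;

2) both questions are decided by a single Cartesian power $f^k$, where $k$ depends only on $n$ and the number of components of $X$.

The main step is a multiple disjunction theorem of Goodwillie--Klein type with metric control, proved by general position. We also answer Kirby's question on small ambient isotopies in all codimensions $\ge3$, and disprove Melikhov's conjecture on the exponent $k$ in every range beyond the metastable one.
\end{abstract}

\maketitle

\section{Introduction}

The singularities of a map can be removable in two senses. A continuous map $f\colon X\to Q$ of a compactum to a manifold is \emph{(discretely) realizable} if it is a uniform limit of embeddings. It is \emph{isotopically realizable} if $f=H_1\circ g$, where $g$ is an embedding and $H_t$ is a \emph{pseudo-isotopy}, that is, a homotopy of $Q$ which starts at the identity and consists of homeomorphisms for $t<1$.

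\v S\v cepin and Akhmet'ev asked when the first property implies the second. Melikhov \cite{Me} showed that the implication can fail in codimension $3$. He also characterized both properties in the metastable range $2m>3(n+1)$, where $n=\dim X$ and $m=\dim Q$, in terms of the map $f^2\colon X^2\to Q^2$ \cite[Criterion 1.7]{Me}. His criterion adds metric control to theorems of Haefliger \cite{Hae1} and Harris \cite{Harr} (see also \cite{RS}), and leaves the following problem.

\begin{problem}
Describe the discretely realizable and the isotopically realizable maps in homotopy-theoretic terms, in all codimensions $\ge3$.
\end{problem}

If the distance to $f$ is ignored, smooth embeddings in codimension $\ge3$ are described by embedding calculus \cite{We}, \cite{GW}. Its convergence rests on the multiple disjunction theorem of Goodwillie and Klein \cite{GK}, whose proof uses Poincar\'e embeddings, surgery, and Goodwillie's theorem on concordances \cite{Go1}. A short proof of convergence, by corrugation, transversality and handle trading, was recently outlined in \cite{JS}.

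These theorems do not bound the distance from the resulting embedding to the given data. Applying them in one small ball after another does not give such a bound either, since each application loses control on the scale of the ball. In this paper we prove a controlled convergence theorem and use it to solve the Realization Problem for smooth embeddings.

Throughout, \emph{$X$ is a closed smooth $n$-manifold, $Q$ is a smooth $m$-manifold without boundary, and $m-n\ge3$}. We fix a complete Riemannian metric on $Q$ in which all balls of radius $\le1$ are strongly convex; such a metric exists by \cite{Gre}. Products carry the maximum metric, ``$\delta$-close'' refers to a strict inequality, and $I=[0,1]$. \emph{Smooth} discrete or isotopic realizability means that the embeddings are smooth and that $H_t$ is a smooth ambient isotopy for $t<1$.

\subsection*{A. The conjectured exponent}

A map $\Psi\colon X^k\to Q^k$ is \emph{isovariant} if it commutes with permutations of the factors and $x_i\ne x_j$ implies $\Psi_i(x)\ne\Psi_j(x)$. Conjecture 1.10 of \cite{Me} says that $f^k$ can take over the role of $f^2$ in the range $m>\frac{(k+1)(n+1)}k$. In particular, it predicts that PL embeddings with isovariantly homotopic $k$-th powers are ambient isotopic in this range. This fails for every $k\ge3$.

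\begin{example}\label{ex}
Let $k\ge3$, $q\ge4$, $n=(k-1)(q-2)+1$ and $m=n+q$. Let $X=X_1\sqcup\dots\sqcup X_k$, where $X_2=S^{n-1}\times S^1$, $X_3=S^q\times S^{n-q}$, and the other components are $n$-spheres. In \S2 we construct embeddings $g,h\colon X\to\R^m$ which are not ambient isotopic, although $g^k$ and $h^k$ are isovariantly homotopic. Here $km-(k+1)(n+1)=q+k-4$, so the conjecture cannot be repaired by changing the additive constant in the range.
\end{example}

We shall see that a sufficiently high power does contain all the information.

\subsection*{B. Realization in codimension at least three}

Let $CX=X\times I/X\times0$ be the cone, and let $\Sigma^k=\Sym^k(CX)$ be its $k$-th symmetric power. We write the points of $\Sigma^k$ as $\mu=[x_1,t_1]+\dots+[x_k,t_k]$ and put
$$|\mu|=\{x_i\mid t_i=1\}\subset X.$$
Thus $\mu$ is a configuration of points, each of which can be gradually switched off. For $a\in I$ let $a\mu$ be the result of multiplying all $t_i$ by $a$. Adding copies of the cone point gives inclusions $\Sigma^j\subset\Sigma^k$ for $j\le k$.

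A \emph{formal embedding of order $k$} is a continuous map $\phi\colon\Sigma^k\to C^\infty(X,Q)$ such that each $\phi_\mu$ smoothly embeds a neighborhood of the finite set $|\mu|$. It is \emph{$\delta$-close to $f$} if every $\phi_\mu$ is. It is \emph{genuine} if all $\phi_\mu$ are equal to one smooth embedding of $X$. Our main result is a $C^0$-dense parametric $h$-principle, in the terminology of \cite{Gro}.

\begin{theorem}\label{main}
For all $n,d,j\ge0$ there are numbers $k\ge j$ and $c$ such that the following holds.

Let $B$ be a compact polyhedron of dimension $\le d$, $B_0$ a subpolyhedron, $f_b\colon X\to Q$, $b\in B$, a continuous family of continuous maps, and $\delta\le1/c$. Let $\phi_b$ be a continuous family of formal embeddings of order $k$, $\delta$-close to $f_b$ and genuine for $b\in B_0$.

Then the family $\phi_b|_{\Sigma^j}$ is homotopic rel $B_0$ to a family of genuine embeddings, through formal embeddings of order $j$ which are $c\delta$-close to $f_b$.
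\end{theorem}

The constants do not depend on $X$, $Q$ or $f_b$. For $Q=\R^m$ the restriction on $\delta$ disappears by rescaling. The proof is given in \S6.

Call a smooth map $\Psi\colon X^k\to Q^k$ \emph{strongly isovariant} if its differential $(TX)^k\to(TQ)^k$ is isovariant (cf.\ \cite{Hae1}, \cite{GKW}). Such a map is itself isovariant, and the $k$-th power of a smooth embedding is an example. In \S7 we deduce the following from Theorem \ref{main}.

\begin{criterion}\label{crit}
There are numbers $K$ and $c$, depending only on $n$, such that the following holds. Let $X$ have $e$ components, let $k\ge eK$ and $\delta\le1/c$, and let $f\colon X\to Q$ be continuous.

(a) $f$ is smoothly realizable iff $f^k$ is a uniform limit of strongly isovariant maps.

(a+) If $f^k$ is $\delta$-close to a strongly isovariant map, then $f$ is $c\delta$-close to a smooth embedding.

(b) $f$ is smoothly isotopically realizable iff there is a homotopy $\Psi_u\colon X^k\to Q^k$ with $\Psi_1=f^k$ which is smooth and strongly isovariant for $u<1$.

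(b+) If such a homotopy stays $\delta$-close to $f^k$, and $\Psi_0=g^k$ for a smooth embedding $g$, then $g$ is taken onto $f$ by a smooth pseudo-isotopy that moves points less than $c\delta$.
\end{criterion}

A single map of a single power is used here. The description of the uncontrolled Taylor tower in \cite{GKW} involves instead a system of maps between different powers, together with higher homotopies.

\subsection*{C. Disjunction and small isotopies}

Let $L$ be a compact subset of $X\times\R^d$, with fibers $L_b\subset X$. An \emph{embedding of $L$ over $\R^d$} is a smooth map $\psi$ from a neighborhood of $L$ to $Q$ such that each $\psi_b=\psi(\cdot,b)$ is injective on $L_b$ and has injective differential at the points of $L_b$. Parameters in a cube or a simplex are regarded as points of its affine hull. The geometric content of Theorem \ref{main} lies in the next statement, proved in \S5.

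\begin{theorem}\label{disj}
Let $C\subset X\times\R^d$ be compact, and let $A_0,\dots,A_r$ be open subsets of $X\times\R^d$ with disjoint closures, where
$$r(m-n-2)>n+d.$$
Let $\phi$ be an embedding over $\R^d\times\Delta^r$ of the set
$$\{(x,b,t)\in C\times\Delta^r\mid t_i=0\text{ whenever }(x,b)\in A_i\}.$$
Suppose that on this set $\phi(x,b,t)$ is $\delta$-close to $f(x,b)$, for a continuous $f\colon C\to Q$.

Then there is an embedding $g$ of $C$ over $\R^d$ which is $c\delta$-close to $f$, where $c=c(n,d,r)$. Near $C\setminus\bigcup A_i$ it agrees with $\phi(\cdot,\cdot,t^*)$, where $t^*=(0,\frac1r,\dots,\frac1r)$.
\end{theorem}

The uncontrolled prototype is the excision theorem of \cite{GK}, which has a sharper additive constant and also provides a homotopy from $\phi$ to $g$. We do not use it. Our tool is a way of extending isotopies that keeps track of the ambient trajectories (Lemma \ref{chain}). Its simplest consequence is the following.

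\begin{theorem}\label{kirby}
A smooth isotopy of $X$ in $Q$ whose tracks have diameter $<\delta$ is covered by a smooth ambient isotopy whose tracks have diameter $<\big(\lfloor\frac n{m-n-2}\rfloor+1\big)\delta$.
\end{theorem}

Kirby \cite{Ki} asked whether, in the metastable range, embeddings joined by a small smooth isotopy are joined by a small smooth ambient isotopy. This was proved in \cite[Theorem 1.13b]{Me}. Theorem \ref{kirby} gives the same answer in all codimensions $\ge3$. The statement is false in codimension $2$ \cite[Example 1.14]{Me}.

\begin{remark}
We count chains of moving points, each of which meets the track of the next. Every link lowers the dimension of the set of such chains by $m-n-2$. Counts of this kind go back to Zeeman's sunny collapsing \cite{Ze}, and underlie \cite{Go1} and \cite[\S5]{Me}. The main point of \S5 is that the count survives $r$ nested isotopy extensions, including their degenerate limits. Reducing a manifold to disjoint discs by punching holes, as we do in \S6, is the basic device of \cite{We} and \cite{GW}.
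\end{remark}

The exponents produced by our proof are large, and we do not treat PL embeddings of polyhedra.

\begin{question}
What is the least exponent for which Criterion \ref{crit} holds?
\end{question}

\section{Verification of the example}

Since $(n-1)+q=m-1$, there is a Hopf link $S^{n-1}\sqcup S^q$ in $\R^m$. Thicken its components to disjoint framed submanifolds $V_2=S^{n-1}\times D^2$ and $V_3=S^q\times D^{n-q+1}$. Choose disjoint $(n+1)$-discs $V_4,\dots,V_k$ outside a ball containing $V_2\cup V_3$. For $i\ge2$ let both $g$ and $h$ embed $X_i$ as $\partial V_i$.

Let $M$ be the complement of $X_2\cup\dots\cup X_k$, and let $\gamma_i\in\pi_{q-1}(M)$ be the meridians. The Pontryagin--Thom construction on the $V_i$ maps $M$ to a wedge of $(q-1)$-spheres and sends the meridians to the generators. By Hilton's theorem the Whitehead product
$$\gamma=[\dots[[\gamma_2,\gamma_3],\gamma_4],\dots,\gamma_k]\in\pi_n(M)$$
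is nonzero.

Let $h(X_1)$ be a small round sphere in $M$. Let $g(X_1)$ be the usual Brunnian representative of $\gamma$ (cf.\ \cite{Hae2}), obtained by iterating the following construction. The Whitehead product of two framed spheres is represented by the boundary of their plumbing. This is again a framed sphere, and a framed disc spanning one of the two spheres surgers the plumbing to a framed disc. Thus $g(X_1)$ bounds a disc in the complement of the other components as soon as any one of them is removed.

The embeddings $g$ and $h$ are not ambient isotopic, since $\gamma\ne0$. They become PL isotopic when any component of $X$ is removed. The powers of these isotopies give the required homotopy on all components of $X^k$, except for $X_1\times\dots\times X_k$ and its permutations.

Let $\Gamma$ be the space of maps $y\colon X_2\times\dots\times X_k\to\R^m$ with $y(x_2,\dots,x_k)\ne x_i$ for all $i$. It contains $M$ as the set of constant maps, and it remains to show that $\gamma$ vanishes in $\Gamma$. It suffices to show this for $[\gamma_2,\gamma_3]$. Working inside the ball that contains $V_2\cup V_3$, we may assume that $k=3$.

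We then compare two maps of the $(2m-3)$-manifold $Y=S^{2q-3}\times X_2\times X_3$ to the space of triples of distinct points in $\R^m$, over the projection to the last two points. The Gauss maps $\omega_{12},\omega_{13},\omega_{23}$ send the space of triples to $(S^{m-1})^3$. The homotopy fiber of this map is $(2m-4)$-connected and has $\pi_{2m-3}=\Z$. The first $k$-invariant is the Arnold class
$$\omega_{12}\omega_{23}\pm\omega_{12}\omega_{13}\pm\omega_{13}\omega_{23}.$$

Since $[\gamma_2,\gamma_3]$ vanishes in the complement of either $X_2$ or $X_3$, our two maps have homotopic $\omega_{12}$ and homotopic $\omega_{13}$. The first homotopy does not depend on $x_3$, and the second does not depend on $x_2$. The only obstruction to lifting them lies in $H^{2m-2}(Y\times I,Y\times\partial I)=\Z$.

Consider the $(m-1)$-dimensional submanifold $Z=\mathrm{pt}\times S^{n-1}\times S^q\times\{\frac12\}$ of $Y\times I$, which has trivial normal bundle. On $Z$ the map $\omega_{23}$ has degree $\pm1$, while $\omega_{12}$ and $\omega_{13}$ factor through spheres of dimension $<m-1$. So we may alter the homotopy of $\omega_{12}$ by adding a framed copy of $Z$ to the preimage of a regular value. By the formula for the $k$-invariant, this changes the obstruction by $\pm1$, with either sign available. Hence the obstruction can be made zero. \qed

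\section{Some facts on close embeddings, cubes and equivariant maps}

Here we collect the known results used below. The first follows from compactness and the tubular neighborhood theorem, and the second is a case of the multijet transversality theorem.

\begin{lemma}\label{close}
An embedding $\psi$ of $L$ over $\R^d$ is also an embedding of some compact neighborhood of $L$. Given $\eps>0$, suppose that $\psi'$ is close enough to $\psi$ on this neighborhood, together with its first derivatives in $x$. Then $\psi'_b=\Theta_b\circ\psi_b$ near $L$ for a smooth family of diffeomorphisms $\Theta_b$ of $Q$, $b\in\R^d$, which are $\eps$-close to the identity. The same holds for families that are only continuous in $b$.
\end{lemma}

\begin{lemma}\label{generic}
Let $e_1,\dots,e_P\colon M\to O$ be smooth maps of manifolds whose values at each point are pairwise distinct. Let $\Delta\subset Q^P$ be a submanifold of codimension $>\dim M$. Then $(\phi e_1,\dots,\phi e_P)$ misses $\Delta$ for a generic smooth $\phi\colon O\to Q$.
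\end{lemma}

A cubical diagram $\mathcal X$ of spaces, indexed by the subsets of a finite set $T$, is \emph{$\kappa$-cartesian} if $\mathcal X(\varnothing)\to\holim_{S\ne\varnothing}\mathcal X(S)$ is $\kappa$-connected. It is \emph{$\kappa$-cocartesian} if $\operatorname{hocolim}_{S\ne T}\mathcal X(S)\to\mathcal X(T)$ is $\kappa$-connected.

\begin{theorem}[{\cite[Theorem 2.5]{Go2}}]\label{BM}
Suppose that for each nonempty $S\subset T$ the face of $\mathcal X$ indexed by the subsets of $S$ is $\kappa(S)$-cocartesian, where $\kappa$ is monotone in $S$. Then $\mathcal X$ is $\kappa_0$-cartesian, where $\kappa_0$ is the minimum of $1-|T|+\sum\kappa(S_i)$ over all partitions $\{S_i\}$ of $T$.
\end{theorem}

\begin{theorem}[see \cite{To}]\label{leray}
Let $\iota$ be the inclusion in $Q^T$ of the space of injections $T\to Q$. The graded sheaf $R^*\iota_*\Z$ is a direct sum over the partitions $\pi$ of $T$. The summand of $\pi$ is a locally constant sheaf of finitely generated free abelian groups on the corresponding diagonal, in degree $(m-1)(|T|-|\pi|)$. Pulling back along the map that forgets a point gives the inclusion of those summands in which this point is a singleton.
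\end{theorem}

\begin{theorem}[\cite{Po}]\label{poenaru}
Every smooth equivariant map between real representations of a finite group is a finite sum of polynomial equivariant maps multiplied by smooth invariant functions.
\end{theorem}

\section{Proof of Theorem \ref{kirby}}

Call a compact set $L\subset X\times\R^d\times I$ \emph{descending} if $(x,b,u')\in L$ and $0\le u\le u'$ imply $(x,b,u)\in L$. Let $\psi$ be an embedding of such a set over $\R^d\times I$.

\begin{definition}
An \emph{$\eps$-chain over $b$ with $l\ge0$ links from $q$ to $q'$} consists of points $q_0,\dots,q_l\in Q$, with $q_0$ $\eps$-close to $q$ and $q_l$ $\eps$-close to $q'$, and of points
$$(y_a,b_a,u_a),\ (y_a,b_a,u'_a)\in L,\qquad u_a\le u'_a,\qquad a=1,\dots,l,$$
such that $b_a$, $\psi(y_a,b_a,u_a)$ and $\psi(y_a,b_a,u'_a)$ are $\eps$-close to $b$, $q_{a-1}$ and $q_a$, respectively.
\end{definition}

\begin{lemma}\label{chain}
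Let $N$ be an integer with $N(m-n-2)>n+d$. For each $\eps>0$ there is a smooth family of ambient isotopies $H_{b,u}$ of $Q$, with $H_{b,0}=\mathrm{id}$, such that

(i) $H_{b,u}(\psi(x,b,0))=\psi(x,b,u)$ for $(x,b,u)$ near $L$;

(ii) for all $b$, $q$ and $u\le u'$ there is an $\eps$-chain over $b$ with at most $N$ links from $H_{b,u}(q)$ to $H_{b,u'}(q)$.
\end{lemma}

Theorem \ref{kirby} follows by taking $d=0$, $L=X\times I$ and $\eps$ small.

\begin{proof}
\emph{Step 1: elementary moves.} Since $n<m$, near each point of a sheet $\psi(\cdot,b,u)$ there is a chart of $Q$ in which no coordinate direction is tangent to that sheet. This persists for nearby points and parameters and for $C^1$-close maps, so finitely many such charts serve for all points near $L$.

Choose a fine smooth partition of unity $\lambda_1,\lambda_2,\dots$, finite near the projection of $L$ to $X\times\R^d$. Divide $I$ into segments of a small length $\tau$. On a segment $[u,u+\tau]$, pass from $\psi(\cdot,\cdot,u)$ to $\psi(\cdot,\cdot,u+\tau)$ through the maps
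$$(x,b)\mapsto\psi\big(x,b,u+\tau(\lambda_1+\dots+\lambda_i)(x,b)\big),\qquad i=0,1,\dots.$$
Two consecutive maps differ only on a set $\supp\lambda_i$. When $\supp\lambda_i\times[u,u+\tau]$ comes close to $L$, both send $\supp\lambda_i$ into one of our charts. We then go from one to the other by changing the $m$ coordinates one at a time.

This gives a smooth homotopy $F(x,b,u)$ on a fixed neighborhood of $L$. As $\tau\to0$ it tends to $\psi$, together with its derivatives in $x$. The interval $I$ is divided into finitely many \emph{moves}, near whose ends we take $F$ to be stationary. Each move has the following property.
\begin{itemize}
\item[($*$)] Only the points of one set $\supp\lambda_i$ move. They move along parallel coordinate lines of one chart, and for fixed $b$ distinct points of this set lie on distinct lines.
\end{itemize}

\emph{Step 2: general position.} Embed $Q$ in a Euclidean space, with tubular retraction $\rho$. Apply Step 1 to $\rho(\psi+\eta)$ for all small vectors $\eta$, obtaining $F^\eta$. For small $\tau$ the derivative of $F^\eta$ in $\eta$ is close to that of $\rho(\psi+\eta)$, hence surjective.

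Step 1 is pointwise in $(x,b)$. So we may substitute a $C^1$-small function $\eta(x,b)$ for $\eta$ and retain ($*$). Denote the result again by $F$. The values of $\eta$ at distinct points can be varied independently. By parametric transversality, for generic $\eta$ the system
$$F(y_{a-1},b,v_a)=F(y_a,b,v'_a),\qquad a=1,\dots,N,$$
has no solution with distinct $y_0,\dots,y_N$. Indeed, it has $Nm$ equations in $d+(N+1)n+2N<Nm$ unknowns.

Consider now a finite chain for $F$ which is exact (that is, has no errors) and time-ordered: $u_1\le u'_1\le u_2\le u'_2\le\cdots$. If $y_a=y_{a'}$ with $a<a'$, replace the links from $a$ to $a'$ by the single link with times $u_a,u'_{a'}$. When no repetitions remain, at most $N$ links are left, by the choice of $\eta$.

\emph{Step 3: thin extension.} During a move the velocity of $F$ is a function times a coordinate vector field. Near $L$, the map $(x,b,u)\mapsto(F(x,b,u),b,u)$ is an embedding into $Q\times\R^d\times I$. Extend this function from the image of a neighborhood of $L$, with support in the $\kappa$-neighborhood of the image of the part of $L$ that lies over $\supp\lambda_i$ during the move. Multiply it by the same coordinate field and integrate. Doing so for all moves gives ambient isotopies $H^\kappa_{b,u}$ which satisfy (i) for $F$.

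Let $\kappa\to0$, and consider any sequence of nonconstant trajectory segments. Pass to a subsequence along which the parameters converge to some $b$, and the relevant times and positions converge too. During one move a trajectory stays on one coordinate line, and it moves only between its first and last visit to the support. The limit positions at these visits have the form $F(y,b,v)$ and $F(y',b,v')$, with $v\le v'$ and $(y,b,v),(y',b,v')\in L$. By ($*$), $y=y'$.

So the limits of the ends of the segments are joined by an exact time-ordered chain with at most one link for each move. By Step 2 they are joined by one with at most $N$ links. It follows that, for any prescribed error, $H^\kappa$ satisfies (ii) for $F$ once $\kappa$ is small.

Finally, if $\tau$ and $\eta$ were small, Lemma \ref{close} gives diffeomorphisms $\Theta_{b,u}$, as close to the identity as we wish, with $F=\Theta\circ\psi$ near $L$. Put $H_{b,u}=\Theta_{b,u}^{-1}\circ H^\kappa_{b,u}\circ\Theta_{b,0}$.
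\end{proof}

\section{Proof of Theorem \ref{disj}}

We shall put the pieces $A_1,\dots,A_r$ in place one at a time. At the $i$-th step the piece $A_i$ is pushed by an ambient isotopy. This isotopy follows all the other points, except for a small set around those points of $A_{i-1}$ where injectivity has failed. A failure at the last step is therefore connected by a system of coincidences to each of $A_0,\dots,A_r$, and general position rules this out.

We first replace the simplex by a cube. Choose a smooth function $\theta\ge0$ on $I$ which vanishes precisely on $[\frac12,1]$. Map $I^r$ to $\Delta^r$ by letting $(t_0,t_1,\dots,t_r)$ be proportional to $(\prod\theta(s_i),s_1,\dots,s_r)$. From now on $\phi$ is a function of $(x,b,s)$.

For $i=1,\dots,r$ choose a smooth function $\chi_i\colon X\times\R^d\to I$ which equals $1$ near the complement of $A_i$ and vanishes outside a small neighborhood of that complement. Put
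$$L^i=\{(x,b,s_{i+1},\dots,s_r)\in C\times I^{r-i}\mid s_l\le\chi_l(x,b)\text{ for all }l>i\}.$$
Let $W$ be the compact set of those points of $L^0$ at which $(x,b)\notin A_0$ or some $s_l\ge\frac12$. If the neighborhoods are small enough, $\phi$ is an embedding of $W$ and is $\delta$-close to $f$ on $W$. Put $N=n+d+r$.

\begin{definition}
Fix $b$, and omit it from the notation. An \emph{event} is a pair $(x,s)$ with $(x,b,s)\in W$. Its \emph{point} is $x$, its \emph{coordinates} are $s_1,\dots,s_r$, and its \emph{place} is $\phi(x,b,s)$.

Let $\sigma\in I^{r-i}$ and $q\in Q$. An \emph{$i$-history of $(x,\sigma,q)$} is a finite set of events, defined by induction. For $i=0$ it is the single event $(x,\sigma)$, whose place must be $q$. For $i>0$ it is the union of $(i-1)$-histories of
$$\big(x,(\chi_i(x),\sigma),q_0\big)\quad\text{and of}\quad
\big(y_a,(u_a,\sigma),q_{a-1}\big),\ \big(y_a,(u'_a,\sigma),q_a\big),\quad a=1,\dots,l.$$
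Here $q_l=q$, $u_a\le u'_a\le\chi_i(y_a)$ and $0\le l\le N$, and we require $l=0$ unless $(x,b)\in\overline A_i$.

An \emph{$i$-collision at $(x,\sigma)$} is defined for $(x,b)\in C\cap\overline A_i$. For $i=0$ it is the empty set of events. For $i>0$ it is the union, for some $q$, $z$ and $u$, of
\begin{itemize}
\item an $i$-history of $(x,\sigma,q)$,
\item an $(i-1)$-history of $(z,(1,\sigma),q)$, and
\item an $(i-1)$-collision at $(z,(u,\sigma))$.
\end{itemize}
\end{definition}

The following properties are immediate by induction. The number of events is bounded in terms of $N$ and $r$. The last $r-i$ coordinates of every event are $\sigma$. A history of $(x,\sigma,q)$ contains an event with point $x$ and an event with place $q$. Histories and collisions are \emph{connected}: any two of their events are joined by a sequence of their events in which consecutive terms share a point or a place.

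Let $R_i$ be the set of those $(x,b,\sigma,q)$ that have an $i$-history, and $Z_i$ the set of those $(x,b,\sigma)$ that have an $i$-collision. Both sets are compact, since they are defined by closed conditions on boundedly many events.

\begin{claim}\label{empty}
For generic $\phi$ the set $Z_r$ is empty.
\end{claim}

\begin{proof}
Consider an $r$-collision, together with its decomposition. Call one of its events \emph{paired} if a different one of its events has the same place. Call the $i$-th coordinate of an event \emph{bound} if it equals $1$, or equals $\chi_i(y)$ for some point $y$ of the collision. Otherwise call it \emph{free}. We first prove:
\begin{itemize}
\item[($**$)] If an $i$-history or an $i$-collision of the decomposition contains a paired event, then it contains a paired event whose first $i$ coordinates are bound.
\end{itemize}

For histories we use induction on $i$, the case $i=0$ being trivial. Take an $i$-history of $(x,\sigma,q)$ containing a paired event, and put $u=\chi_i(x)$. If one of its constituent $(i-1)$-histories with $i$-th coordinate $u$ contains a paired event, the induction hypothesis finishes the proof.

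Suppose that none does. Then $l>0$, so $(x,b)\in\overline A_i$. As the closures of the $A$'s are disjoint, any $(i-1)$-history of $x$ with parameter $(u,\sigma)$ is the single event $e=(x,(1,\dots,1,u,\sigma))$. By our supposition $e$ is unpaired, and its place is $q_0$.

The constituent history of $(y_1,(u_1,\sigma),q_0)$ contains an event with place $q_0$, which must be $e$. Hence $u_1=u$, and so this constituent has no paired events. Being connected, it has only one point, so $y_1=x$. Now $u=u_1\le u'_1\le\chi_i(x)=u$. Thus both constituents with $a=1$ equal $\{e\}$, and $q_1=q_0$. Repeating this for $a=2,\dots,l$, we find that the whole history is $\{e\}$, a contradiction.

In an $i$-collision with $i>0$, the two histories have a connected union, which involves the distinct points $x$ and $z$. So one of them contains a paired event. In the second history the $i$-th coordinate is $1$, so in either case ($**$) follows from the case of histories.

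Let $P$ be the number of paired events of the $r$-collision. Suppose that a paired event has a free $i$-th coordinate, equal to $u$. It lies in an $(i-1)$-history or an $(i-1)$-collision of the decomposition, all of whose events have $i$-th coordinate $u$. By ($**$), $u$ is the \emph{first} free coordinate of some paired event, in position $i$. Therefore there are at most $P$ such pairs $(i,u)$.

Let the paired events have $P-h$ distinct places, and let the collision have $p$ distinct points. Each of these places is shared by at least two events, so $P\le2h$. Connectedness gives $p\le h+1$. The collision has a point in each of $\overline A_0,\dots,\overline A_r$, so $p\ge r+1$ and $h\ge r$.

The $P$ paired events are smooth functions of $b$, the $p$ points and the free coordinates, according to one of finitely many patterns. So they range over finitely many smooth families of dimension at most
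$$d+np+P\le d+n+(n+2)h<mh,$$
the last inequality holding because $h(m-n-2)\ge r(m-n-2)>n+d$. The events are distinct, and their places lie on a diagonal of $Q^P$ of codimension $mh$. By Lemma \ref{generic} this is impossible for generic $\phi$.
\end{proof}

Perturb $\phi$ so that $Z_r=\varnothing$. It is enough to prove the theorem for the perturbed map. Indeed, by Lemma \ref{close} the original values near $C\setminus\bigcup A_i$ can be restored afterwards by composing with small diffeomorphisms of $Q$.

\begin{claim}\label{push}
For each $i=0,\dots,r$ and each $\eps>0$ there are a compact set
$$G^i\subset L^i\cap\big(\overline A_i\times[0,1)^{r-i}\big)$$
and a smooth map $\psi^i$ from a neighborhood of $L^i\setminus G^i$ to $Q$ such that

(i) $\psi^i$ is an injective immersion on each fiber of $L^i\setminus G^i$ over $\R^d\times I^{r-i}$;

(ii) $G^i$ lies in the $\eps$-neighborhood of $Z_i$, and the graph of $\psi^i$ over $L^i\setminus G^i$ lies in the $\eps$-neighborhood of $R_i$;

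(iii) $\psi^i(x,b,\sigma)=\phi(x,b,1,\dots,1,\sigma)$ near the points of $L^i$ at which $(x,b)\notin A_0\cup\dots\cup A_i$.
\end{claim}

\begin{proof}
For $i=0$ take $\psi^0=\phi$ and $G^0=L^0\cap(\overline A_0\times[0,\frac12]^r)$.

Suppose that $\psi=\psi^{i-1}$ and $G=G^{i-1}$ are given, with error $\eps'$. Write the points of $L^{i-1}$ as $(x,b,u,\sigma)$. Project $G$ to $X\times\R^d\times I^{r-i}$ by forgetting $u$, and let $T$ be an open neighborhood of the image, within distance $\eps'$ of it. Take $T$ so small that $\overline T$ misses $\overline A_i\times I^{r-i}$ and all faces $s_l=1$, $l>i$.

The set
$$L=\{(x,b,u,\sigma)\in L^{i-1}\mid(x,b,\sigma)\notin T\}$$
is descending in $u$ and disjoint from $G$, so $\psi$ is an embedding of it. Apply Lemma \ref{chain} with parameters $(b,\sigma)$ and error $\eps'$. This is allowed with our $N$, since there are fewer than $d+r$ parameters. Define
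$$\psi^i(x,b,\sigma)=\begin{cases}H_{(b,\sigma),1}\big(\psi(x,b,0,\sigma)\big)&\text{if }(x,b)\in A_i,\\ \psi(x,b,1,\sigma)&\text{if }(x,b)\notin A_i.\end{cases}$$
By \ref{chain}(i) the two formulas agree near the points of $L^i\setminus T$ at which $(x,b)\notin A_i$, in particular over the frontier of $A_i$. So $\psi^i$ is a smooth fiberwise immersion near $L^i$, and (iii) holds.

On $L^i\setminus T$ the map $\psi^i$ is given by the first formula, so it is fiberwise injective there. Outside $A_i$ it is given by the second, and is fiberwise injective because $G$ misses the face $u=1$. So every double point involves a point of $A_i$ and a point of $T$. Hence (i) holds with
$$G^i=\{(x,b,\sigma)\in L^i\mid(x,b)\in\overline A_i,\ \psi^i(x,b,\sigma)=\psi^i(z,b,\sigma)\text{ for some }(z,b,\sigma)\in L^i\cap\overline T\}.$$
This set is compact, and it misses the faces $s_l=1$ because $\overline T$ does.

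To obtain (ii), it suffices to show that as $\eps'\to0$, all accumulation points of the graphs of $\psi^i$ over $L^i$ lie in $R_i$, and those of the sets $G^i$ lie in $Z_i$.

For the graphs outside $A_i$ this follows from the induction hypothesis, with $l=0$. Let $(x,b)\in A_i$ and $u=\chi_i(x,b)$. Then $(x,b,u,\sigma)\in L$, so the trajectory of $\psi(x,b,0,\sigma)$ passes through $\psi(x,b,u,\sigma)$ at time $u$. By \ref{chain}(ii) there is an $\eps'$-chain with at most $N$ links from there to $\psi^i(x,b,\sigma)$. Its starting point and the ends of its links are values of $\psi$ on $L$, so in the limit they have $(i-1)$-histories. The times of the links satisfy $u_a\le u'_a\le\chi_i(y_a,b_a)$. The union of these histories is an $i$-history of the limit point.

A point of $G^i$ comes with a point $(z,b,\sigma)\in\overline T$ that has the same image. In the limit $(z,b,u,\sigma)\in Z_{i-1}$ for some $u$, and the common image has the two histories needed for an $i$-collision.
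\end{proof}

\begin{proof}[Proof of \ref{disj}]
Take $i=r$ in Claim \ref{push}. Since $Z_r$ is empty, so is $G^r$. Thus $g=\psi^r$ is an embedding of $L^r=C$ with the required values near $C\setminus\bigcup A_i$.

The place of an event is $\delta$-close to the value of $f$ at its point. So if two events share a place, the values of $f$ at their points are $2\delta$-close. A history is connected and has a bounded number of events. Hence $q$ lies within a bounded multiple of $\delta$ from $f(x,b)$ whenever $(x,b,q)\in R_r$. Taking $\eps<\delta$ in (ii) gives the estimate for $g$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We prove an existence statement in which the domain varies with the parameter. The homotopy is then a special case.

\begin{lemma}\label{vary}
For all $n,d$ there are $k$ and $c$ such that the following holds. Let $B$, $B_0$, $f_b$ and $\delta$ be as in Theorem \ref{main}, and let $C\subset X\times B$ be compact. Let $\phi\colon B\times\Sigma^k\to C^\infty(X,Q)$ be continuous. Suppose that $\phi_{b,\mu}$ is $\delta$-close to $f_b$, embeds a neighborhood of $C_b\cap|\mu|$, and does not depend on $\mu$ when $b\in B_0$.

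Then there is a continuous family of smooth maps $g_b\colon X\to Q$ such that $g_b$ is $c\delta$-close to $f_b$, embeds a neighborhood of $C_b$, and equals $\phi_{b,\mu}$ when $b\in B_0$.
\end{lemma}

\begin{proof}[Proof of \ref{main} modulo \ref{vary}]
Let $B'=B\times(\Sigma^j\times[0,2]/\Sigma^j\times0)$, with points $(b,\nu,u)$. It is a compact polyhedron of dimension at most $d+j(n+1)+1$. Let $k'$ be given by Lemma \ref{vary} for this dimension, and put $k=k'+j$. Apply the lemma to
$$\phi'_{(b,\nu,u),\mu}=\phi_{b,\ \min(1,2-u)\mu+\min(1,u)\nu},\qquad\mu\in\Sigma^{k'},$$
with $C=\{(x,b,\nu,u)\mid u\le1\text{ or }x\in|\nu|\}$ and $B'_0=\{u=2\text{ or }b\in B_0\}$. The hypotheses hold, since this map embeds a neighborhood of $|\mu|$ for $u\le1$ and a neighborhood of $|\nu|$ for $u\ge1$.

For all $b$ and $u$, the resulting map $\nu\mapsto g_{(b,\nu,u)}$ is a formal embedding of order $j$. It equals $\phi_b|_{\Sigma^j}$ if $u=2$ or $b\in B_0$, and it is genuine if $u=0$.
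\end{proof}

To prove \ref{vary} we need two lemmas. The first cuts $X$ into discs, and the second deals with the discs.

\begin{lemma}\label{walls}
Given $r_0,\dots,r_n$ and $\eta>0$, there are closed sets $Y_{p,i}\subset X$, $0\le p\le n$, $0\le i\le r_p$, which are pairwise disjoint for each fixed $p$ and have the following property. If at least one $Y_{p,i}$ is removed from $X$ for each $p$, the rest has finitely many components, each diffeomorphic to $\R^n$ and of diameter $<\eta$.
\end{lemma}

\begin{proof}
Take the barycentric subdivision of a smooth triangulation of $X$. Let $\lambda_p$ be the barycentric coordinate that belongs to the barycenters of $p$-simplices, and put $y_p=\lambda_p/\max(\lambda_0,\dots,\lambda_n)$. The map $y\colon X\to I^{n+1}$ makes $X$ a cubical complex, each cube being mapped isomorphically onto a face. Let $Y_{p,i}=y_p^{-1}(F_{p,i})$, where the $F_{p,i}\subset(0,1)$ are disjoint, finite and sufficiently dense.

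After the removal we are left with the preimages of small boxes $J=J_0\times\dots\times J_n$, where each relatively open interval $J_p$ contains at most one end of $I$. Choose $z\in J$ such that $z_p$ is that end whenever there is one. Every face of $I^{n+1}$ that meets $J$ contains $z$. So each component of $y^{-1}(J)$ is a small open cone neighborhood of a point of $y^{-1}(z)$. It is PL homeomorphic to $\R^n$, hence diffeomorphic to it \cite{Mu}.
\end{proof}

\begin{lemma}\label{discs}
Let $U_i$, $i\in T$, be open balls of radius $\le1$ in $Q$, where $T$ is finite and $|T|\ge2$. For $S\subset T$ let $E(S)$ be the space of injective immersions $S\times\R^n\to Q$ that send $i\times\R^n$ into $U_i$. Then $E(T)\to\holim_{S\subsetneq T}E(S)$ is $\lceil|T|/2\rceil$-connected.
\end{lemma}

\begin{proof}
Let $Z(S)\subset\prod_{i\in S}U_i$ be the set of tuples of distinct points. Taking $1$-jets at the origins gives a natural weak equivalence from $E(S)$ to the product of $Z(S)$ and the $S$-th power of a Stiefel manifold. The cube formed by these powers is homotopy cartesian, so we may replace $E$ by $Z$.

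Each $Z(S)$ is simply connected, as $m\ge3$. Every diagonal of $\prod U_i$ is empty or contractible, by convexity. So by Theorem \ref{leray} and the Leray spectral sequence, $H^*(Z(S))$ is a direct sum of free groups indexed by those partitions of $S$ whose diagonals are nonempty. The forgetful maps induce the evident inclusions of summands.

Consider the face of the cube formed by forgetting the subsets of a nonempty $S\subset T$. The cohomology of its total cofiber, shifted down by $|S|$, is the sum over the partitions of $T$ in which no element of $S$ is a singleton. These summands have degree at least $(m-1)\lceil|S|/2\rceil$. The homotopy colimit of the punctured face is simply connected, so by the Hurewicz theorem the face is $(|S|+\lceil|S|/2\rceil)$-cocartesian. Now apply Theorem \ref{BM}.
\end{proof}

\begin{proof}[Proof of \ref{vary}]
Define $r_n,\dots,r_0$ successively by $r_p=n+2d+2+r_{p+1}+\dots+r_n$. Put
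$$\ell=d+r_0+\dots+r_n,\qquad k=2\ell(\ell+1).$$
By compactness there is an $\eta>0$ such that each $\phi_{b,\mu}$ is an injective immersion on the set
\begin{equation}\tag{$\dagger$}
\{x\mid x\text{ is $\eta$-close to }|\mu|,\text{ and }(x,b)\text{ is $\eta$-close to }C\}.
\end{equation}
For $b\in B_0$ the first condition can be dropped, since then $\phi_{b,\mu}$ does not depend on $\mu$, and $k\ge2$.

Choose the sets $Y_{p,i}$ of Lemma \ref{walls}, and a triangulation of $B$ with $B_0$ a full subcomplex. Write $\st\sigma$ for the union of the closed simplices containing $\sigma$. Make both choices so fine that each set $V\times\st\sigma$, where $V$ is a component as in \ref{walls}, has diameter $<\eta$ and has image under $f$ of diameter $<\delta$.

\emph{Step 1: a diagram of embeddings of discs.} Let $\mathcal P$ be the poset of tuples $\alpha=(\sigma,S_0,\dots,S_n)$, where $\sigma$ is a simplex of $B$ and $\varnothing\ne S_p\subset\{0,\dots,r_p\}$, ordered by inclusion. Its order complex is
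$$|\mathcal P|=B\times\Delta^{r_0}\times\dots\times\Delta^{r_n},$$
of dimension $\le\ell$. Let $\dim\alpha$ be the dimension of the corresponding product cell.

Let $\mathcal V_\alpha$ be the set of those components $V$ of $X\setminus\bigcup_p\bigcup_{i\in S_p}Y_{p,i}$ for which $V\times\st\sigma$ meets $C$. If $\alpha<\alpha'$, each $V'\in\mathcal V_{\alpha'}$ lies in a unique $V\in\mathcal V_\alpha$. Choose points $x_V\in V$ and $b_\sigma\in\sigma$. Let $U_{\alpha,V}$ be the open ball of radius $2(\dim\alpha+1)\delta$ about $f_{b_\sigma}(x_V)$. Then $U_{\alpha,V}\subset U_{\alpha',V'}$, and all radii are $\le1$ if $c$ is large.

Let $E_\alpha$ be the space of injective immersions of $\bigcup\mathcal V_\alpha$ that send each $V$ into $U_{\alpha,V}$. Restriction makes $E$ a diagram over $\mathcal P$. By a \emph{section} of such a diagram we mean a point of its homotopy limit, that is, a compatible choice of a map from each simplex $\alpha_0<\dots<\alpha_l$ of $|\mathcal P|$ to $E_{\alpha_l}$. Over the part of $|\mathcal P|$ where $b\in B_0$, the maps $\phi_{b,\mu}$ define a section of $E$. We shall extend it over $|\mathcal P|$.

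Let $E^i_\alpha$ be the homotopy limit of the spaces of such immersions of at most $i$ of the components. Explicitly, a point of $E^i_\alpha$ is a family $e_\tau$, indexed by those $\tau\in I^{\mathcal V_\alpha}$ that have at most $i$ nonzero coordinates. Here $e_\tau$ is an injective immersion of $\bigcup\{V\mid\tau_V=1\}$ which sends each $V$ into $U_{\alpha,V}$, and $e_\tau|_V$ depends continuously on $\tau$.

For $i\ge|\mathcal V_\alpha|$ the natural map $E_\alpha\to E^i_\alpha$ is a homotopy equivalence. The map $E^i_\alpha\to E^{i-1}_\alpha$ is a fibration, whose fibers are products of homotopy fibers of the maps in Lemma \ref{discs} with $|T|=i$. Hence $E_\alpha\to E^{2\ell}_\alpha$ is $\ell$-connected.

For $\alpha<\alpha'$, push $\tau'\in I^{\mathcal V_{\alpha'}}$ forward to $\tau\in I^{\mathcal V_\alpha}$ by $\tau_V=\max\{\tau'_{V'}\mid V'\subset V\}$, where $\max\varnothing=0$. This makes $E^{2\ell}$ a diagram over $\mathcal P$, and $E\to E^{2\ell}$ a map of diagrams.

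\emph{Step 2: a section.} Take a point of a simplex $\alpha_0<\dots<\alpha_l$, with barycentric coordinates $w_0,\dots,w_l$ and projection $b\in B$. Take $\tau\in I^{\mathcal V_{\alpha_l}}$ with at most $2\ell$ nonzero coordinates, and let $\tau^a$ be its push-forward to $\alpha_a$. Put
$$\mu=\sum_{a=0}^l\ \sum_{V\in\mathcal V_{\alpha_a}}\Big[x_V,\ \frac{w_a\,\tau^a_V}{\max(w_0,\dots,w_l)}\Big].$$
At most $k$ terms differ from the cone point, so $\mu\in\Sigma^k$.

If $w_a$ is maximal, every component with $\tau_V=1$ lies in a member of $\mathcal V_{\alpha_a}$ whose chosen point belongs to $|\mu|$. So the union of these components lies in the set ($\dagger$). Also $\phi_{b,\mu}$ sends each of them into its ball. Let $e_\tau$ be the restriction of $\phi_{b,\mu}$ to this union.

The formula is compatible with passing to faces, so it defines a section of $E^{2\ell}$. Over $B_0$ this is the image of the given section of $E$. The simplices of $|\mathcal P|$ have dimension $\le\ell$, and the maps $E_\alpha\to E^{2\ell}_\alpha$ are $\ell$-connected. Lifting up to homotopy, one simplex at a time, we obtain a section of $E$ which extends the given one.

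\emph{Step 3: filling the holes.} Embed $B$ in $\R^{2d+1}$. Choose open neighborhoods $O_{p,i}$ of the $Y_{p,i}$, with disjoint closures for each fixed $p$. Put $A_{p,i}=O_{p,i}\times(\R^{2d+1}\setminus B_0)$. For $0\le p\le n+1$ let $C^p$ be the compact set of all
$$(x,b,t^p,\dots,t^n)\in C\times\Delta^{r_p}\times\dots\times\Delta^{r_n}$$
such that $t^{p'}_i=0$ whenever $p'\ge p$ and $(x,b)\in A_{p',i}$.

Our section gives an injective immersion near each fiber of $C^0$; over $B_0$ we use the whole of $\phi_{b,\mu}$. To have it defined on a neighborhood of $C^0$, precompose the parameters with self-maps of $B$ and of the $\Delta^{r_p}$ that send each closed simplex into itself. On $B$ use a map that retracts a neighborhood of $B_0$ onto $B_0$. On $\Delta^{r_p}$ use a map that turns all sufficiently small coordinates into zeros. Extend to nearby Euclidean parameters by neighborhood retractions, and smooth in the parameters. We obtain an embedding of $C^0$ which is $(2\ell+5)\delta$-close to $f$.

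By the choice of $r_p$, Theorem \ref{disj} turns an embedding of $C^p$ into an embedding of $C^{p+1}$. It multiplies the bound on the distance to $f$ by a constant, and over $B_0$ it merely substitutes $t^*$ for $t^p$. After $n+1$ steps we have an embedding $g$ of $C^{n+1}=C$.

Over $B_0$ it differs from $\phi_{b,\mu}$ only by the smoothing, which we undo by Lemma \ref{close}. Finally, extend $g_b$ to all of $X$ by joining it to $\phi_{b,0}$ along short geodesics outside a small neighborhood of $C$.
\end{proof}

\section{Proof of Criterion \ref{crit}}

The ``only if'' parts follow by taking $k$-th powers. For the rest we convert isovariant maps into formal embeddings.

\begin{lemma}\label{convert}
Let $k\ge2(n+1)ej$ and $\delta\le1$. A strongly isovariant map $\Psi\colon X^k\to Q^k$ which is $\delta$-close to $f^k$ gives a formal embedding of order $j$ which is $\delta$-close to $f$.

A smooth family $\Psi_u$, $u\in[0,1)$, with continuous bounds $\delta(u)\le1$, gives a continuous family of formal embeddings with the same bounds. If $\Psi_0=g^k$, its initial member is homotopic to $g$ through formal embeddings $\delta(0)$-close to $f$.
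\end{lemma}

\begin{proof}
Embed $X$ and $Q$ in Euclidean spaces, and extend $\Psi$ to a smooth equivariant map between their $k$-th powers. A polynomial in the vectors $x_1,\dots,x_k$ which is symmetric in $x_2,\dots,x_k$ is a polynomial in $x_1$ and the power sums of all $k$ vectors. So Theorem \ref{poenaru} gives
$$\Psi_i(x_1,\dots,x_k)=P_D(x_i),\qquad D=x_1+\dots+x_k\in\Sym^kX,$$
where $P_D$ is a polynomial map whose coefficients are smooth symmetric functions of $x_1,\dots,x_k$.

By isovariance $P_D$ is injective on the points of $D$. Suppose that $x_1=x_2$, and let $v\ne0$ be tangent to $X$ there. The coefficients of $P_D$ have zero derivative along $(v,-v,0,\dots,0)$, by symmetry. So the first two components of the image of this vector under $d\Psi$ are $\pm dP_D(v)$. They are distinct, hence $dP_D(v)$ is a nonzero vector tangent to $Q$.

Near the points of $D$, compose $P_D|_X$ with the tubular retraction onto $Q$. Away from them, join the result along short geodesics to the map $x\mapsto\Psi_1(x,\dots,x)$, using a cutoff symmetric in $x_1,\dots,x_k$. This gives smooth maps $\phi_D\colon X\to Q$, continuous in $D$ and $\delta$-close to $f$. Each $\phi_D$ embeds a neighborhood of the set of multiple points of $D$.

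Cover each component of $X$ by $n+1$ open sets that are contractible in $X$. For each of these $(n+1)e$ sets $O_a$, choose a homotopy $h_a\colon O_a\times I\to X$ from a constant $*_a$ to the inclusion. Choose continuous functions $\beta_a\colon X\to I$, supported in $O_a$, with $\max_a\beta_a=1$. Put
$$D[x,t]=\sum_ah_a\big(x,t\beta_a(x)\big),$$
where the $a$-th term is $*_a$ if $x\notin O_a$. This is a continuous map $CX\to\Sym^{(n+1)e}X$, and $x$ belongs to $D[x,1]$.

For $\mu=\sum[x_i,t_i]\in\Sigma^j$, let $D(\mu)$ be $2\sum D[x_i,t_i]$, completed to $k$ points by copies of a base point. Every point of $|\mu|$ is a multiple point of $D(\mu)$. So $\mu\mapsto\phi_{D(\mu)}$ is the required formal embedding.

For a family, treat $u$ as a coordinate on a trivial summand of the representation, and let the width of the cutoff depend on $u$. If $\Psi_0=g^k$, the computation above shows that $\phi_D$ and $g$ have the same $1$-jets at the multiple points of $D$. The geodesic homotopy between them preserves these jets.
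\end{proof}

\begin{proof}[Proof of \ref{crit}]
Let $j_1$ be the order that Theorem \ref{main} requires for $d=1$ and $j=0$. Let $j_2\ge j_1$ be the order that it requires for $d=0$ and $j=j_1$. Put $K=2(n+1)j_2$. Then (a+), and hence (a), follows from Lemma \ref{convert} and Theorem \ref{main}.

In (b) we may discard an initial segment of the homotopy, so that it stays $\delta$-close to $f^k$, as in (b+). Lemma \ref{convert} gives formal embeddings $\phi_u$ of order $j_2$, $u\in[0,1)$, which tend to $f$ as $u\to1$. Choose $0=u_0<u_1<\cdots$, tending to $1$, so that $\phi_u$ is $2^{-i}\delta$-close to $f$ for $u\ge u_i$.

By Theorem \ref{main} with $d=0$, each $\phi_{u_i}$ is joined to a smooth embedding $g_i$ by a path of formal embeddings of order $j_1$ within $c_12^{-i}\delta$ of $f$. In (b+) we take $g_0=g$, using the last assertion of Lemma \ref{convert}. So $g_i$ and $g_{i+1}$ are joined by a path of formal embeddings of order $j_1$ within $c_12^{-i}\delta$ of $f$.

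By Theorem \ref{main} with $(B,B_0)=(I,\partial I)$, they are joined by an isotopy within $c_22^{-i}\delta$ of $f$, which we may take to be smooth. By Theorem \ref{kirby} it is covered by a smooth ambient isotopy that moves points less than $c_32^{-i}\delta$. Here $c_1,c_2,c_3$ depend only on $n$.

Perform these ambient isotopies in succession on the intervals $[u_i,u_{i+1}]$, each made stationary near its ends. Since $Q$ is complete, the resulting diffeomorphisms $H_u$ converge uniformly to a map $H_1$ as $u\to1$. This pseudo-isotopy moves points less than $2c_3\delta$, and $H_1\circ g_0=\lim g_i=f$.
\end{proof}

\end{document}
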